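\documentclass[10pt,a4paper]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage[margin=25mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathcal D}
\newcommand{\Pp}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ind}{\mathbf 1}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\Kn}{K^{\mathrm{near}}}
\newcommand{\Kf}{K^{\mathrm{far}}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}{Remark}[section]

\begin{document}

\title{\Large\bfseries Quantitative propagation of chaos for repulsive
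Vlasov--Riesz--Fokker--Planck equations by removal of one particle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a short proof of quantitative propagation of chaos in total
variation for repulsive Vlasov--Riesz--Fokker--Planck (VRFP) equations on
$\T^d$ and $\R^d$. The potential has singularity $|x|^{-s}$, $0<s<d-1$,
and no cutoff is imposed. The estimate holds on any finite interval on
which the limiting field is bounded and Lipschitz. It is linear in the
order of the marginal, and its rate does not depend on the length of the
interval. It contains the theorem of Jiang and Wu for $s<d/2$. For the
three-dimensional repulsive Vlasov--Poisson--Fokker--Planck (VPFP)
equation, it bounds the error in the $k$-particle marginal by
$C_TkN^{-1/3}$ for every finite $T$. We compare the $N$-particle law with
the law of $N-1$ interacting particles and one independent mean-field
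particle. The distance between these two laws satisfies a single linear
Gronwall inequality.
\end{abstract}

\section{Introduction}\label{sec:intro}

This paper concerns the mean-field limit of second-order stochastic
particles that repel each other through a Riesz potential. Jiang and Wu
\cite{JW} proved convergence in total variation, at an algebraic rate, on
any finite interval of regularity of the limit. Theorem~\ref{thm:main}
recovers and strengthens their result by a more elementary argument, which
uses no hierarchy of marginal equations. Theorem~\ref{thm:coulomb} is its
consequence for the Coulomb interaction in three dimensions.

\subsection{The models}

Throughout, $d\ge2$, $0<s<d-1$, $\sigma>0$ and $c>0$. Positions lie in
$\D=\R^d$ or $\D=\T^d=(\R/\mathbb Z)^d$, and $\Omega=\D\times\R^d$. On the
torus, $|x|$ is the distance from $x$ to the origin. On $\R^d$ the
potential is $\phi(x)=1+c|x|^{-s}$. On $\T^d$ it is any even function
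$\phi\ge1$, smooth off the origin, such that $\phi-c|x|^{-s}$ extends
smoothly across the origin. In both cases the force $K=-\nabla\phi$ is
odd, and
\begin{equation}\label{eq:kernel}
 \phi(x)\le C(1+|x|^{-s}),\qquad |K(x)|\le C|x|^{-s-1}.
\end{equation}

The particles obey
\begin{equation}\label{eq:particles}
 \dd X_i=V_i\dd t,\qquad
 \dd V_i=\frac1N\sum_{j\ne i}K(X_i-X_j)\dd t+\sqrt{2\sigma}\dd B_i,
 \qquad 1\le i\le N.
\end{equation}
The initial states are independent with common density $f_0$, and the
$B_i$ are standard Brownian motions in $\R^d$, independent of each other
and of the initial states. Proposition~\ref{prop:dynamics} shows that
\eqref{eq:particles} is well posed for the data considered below. The
limit is the VRFP equation
\begin{equation}\label{eq:vrfp}
 \partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=\sigma\Delta_vf,\qquad
 E=K*\rho,\qquad \rho=\int_{\R^d}f\dd v,\qquad f(0)=f_0.
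\end{equation}
The case $\D=\R^3$, $s=1$ is the repulsive VPFP equation.

\paragraph{Notation.}
The law of \eqref{eq:particles} at time $t$ is $F_N(t)$, and its marginal
in the first $k$ particles is $F_{N,k}(t)$. We put $z_i=(x_i,v_i)$,
$f_t=f(t,\cdot)$, $\rho_t=\rho(t,\cdot)$ and
$\langle x\rangle=(1+|x|^2)^{1/2}$. The operators $\nabla_V$ and
$\Delta_V$ act on all velocity variables present. Measures are identified
with their densities, and $\|\cdot\|_{\TV}$ is normalized to agree with
the $L^1$ norm $\|\cdot\|_1$. As in \cite{JW}, a solution of
\eqref{eq:vrfp} is called \emph{classical} if $f\in C([0,T];L^1)$, the
derivatives $\partial_tf$, $\nabla_xf$, $\nabla_vf$, $D_v^2f$ are
continuous for $0<t\le T$, and the equation holds pointwise for these
times.

\subsection{Main results}

\begin{assumption}[Limiting solution]\label{ass:limit}
Equation \eqref{eq:vrfp} has a nonnegative classical solution of unit mass
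on $[0,T]$, with $E\in C([0,T];W^{1,\infty}(\D))$. There are $C_0\ge1$ and
$a_0>0$ such that
\begin{equation}\label{eq:data}
 0\le f_0(x,v)\le C_0\,w(x)e^{-a_0|v|^2},\qquad
 w(x)=\langle x\rangle^{-M},
\end{equation}
where $M>d$ if $\D=\R^d$, and $M=0$ if $\D=\T^d$.
\end{assumption}

The rate of convergence is
\begin{equation}\label{eq:rate}
 \varepsilon_N=
 \begin{cases}
  N^{-1/2},&s<d/2-1,\\
  N^{-1/2}(1+\log N)^{1/2},&s=d/2-1,\\
  N^{-(d-s-1)/d},&s>d/2-1.
 \end{cases}
\end{equation}

\begin{theorem}\label{thm:main}
Let $0<s<d-1$, and let Assumption~\ref{ass:limit} hold. There is
$C_T\ge1$ such that, for all $1\le k\le N$,
\begin{equation}\label{eq:main}
 \sup_{0\le t\le T}\|F_{N,k}(t)-f_t^{\otimes k}\|_{\TV}
 \le C_T\,k\,\varepsilon_N.
\end{equation}
The constant depends only on $d,s,\sigma,T$, the domain, the potential,
$C_0,a_0,M$ and $\sup_{t\le T}\|E(t)\|_{W^{1,\infty}}$.
\end{theorem}

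\begin{remark}\label{rem:recover}
Let $s<d/2$, $2\le q<\infty$ and $q>d/(d-s-1)$. Theorem~1.2 of \cite{JW}
provides $C_T,c_T\ge1$ such that the left side of \eqref{eq:main} is at
most
\begin{equation}\label{eq:JW}
 C_T^k\bigl(N^{-\gamma_T}+N^{-(d/s-2)}\bigr),\qquad
 \gamma_T=q^{-1}e^{-c_TT}.
\end{equation}
Its hypotheses are Assumption~\ref{ass:limit} together with
$E\in C([0,T];C_b^1)$ and $\nabla_vf\in L^1((0,T)\times\Omega)$. In each
case of \eqref{eq:rate} we have $\varepsilon_N\le C_qN^{-1/q}$; in the
middle case, note that the condition on $q$ reads $q>2$. Since $k\le2^k$,
estimate \eqref{eq:main} implies \eqref{eq:JW} with $c_T=1$.
\end{remark}

\begin{remark}
The condition $s<d-1$ says exactly that $K$ is locally integrable. The
repulsive sign is used only in Proposition~\ref{prop:dynamics}, to bound
the kinetic energy and exclude collisions. We do not claim that the rate
\eqref{eq:rate} is optimal.
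\end{remark}

In the Coulomb case the limiting solution is global, and we obtain the
following improvement of \cite[Theorem~1.3]{JW}.

\begin{theorem}[Three-dimensional VPFP]\label{thm:coulomb}
Let $\D=\R^3$ and $s=1$. Let $f_0\in C^3(\R^6)$ be a probability density
whose derivatives of order $0$ to $3$ are bounded by a multiple of
$\langle x\rangle^{-M}e^{-a_0|v|^2}$, with $M>3$ and $a_0>0$. Let $f$ be
the global classical solution of \eqref{eq:vrfp}. For each finite $T$
there is $C_T=C(T,\sigma,c,f_0)$ such that
\[
 \sup_{0\le t\le T}\|F_{N,k}(t)-f_t^{\otimes k}\|_{\TV}
 \le C_T\,k\,N^{-1/3},\qquad 1\le k\le N.
\]
\end{theorem}

\paragraph{Relation to previous work.}
We refer to Sznitman \cite{Sznitman} for the theory with Lipschitz forces.
Jabin and Wang \cite{JabinWang} treated kinetic systems with bounded
forces by relative entropy. Carrillo, Choi and Salem \cite{CCS} and Huang,
Liu and Pickl \cite{HLP} derived the VPFP equation from particles with an
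$N$-dependent cutoff. Hao, Zhang and Zhao \cite{HZZ} obtained entropy
estimates on path space for singular forces in a kinetic Kato class.

One approach to more singular forces rests on the weighted $L^q$ estimates
of Bresch, Jabin and Soler \cite{BJS} for the BBGKY hierarchy. Feng and
Wang \cite{FengWang} made these estimates applicable to product data for
$s<d/2$, and so derived the three-dimensional VPFP equation for short
times. Jiang and Wu \cite{JWshort} obtained the short-time bound
$C^k(N^{-1/q}+N^{-(d/s-2)})$. Their later paper \cite{JW}, which is the
closest to ours, reaches arbitrary finite times. It conditions the initial
law, truncates the empirical far field, estimates one weighted hierarchy
for the marginals and another for the errors, and finally removes the
truncation by coupling. We take the setting from that paper, but use none
of these steps and none of its lemmas.

A second approach is the duality method of Bresch, Duerinckx and Jabin
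\cite{BDJ}, which covers locally square-integrable forces through a
hierarchy of dual correlations. Duerinckx and Jabin \cite{DJ} extended it
to the two-dimensional Coulomb force. Nam and Nguyen \cite{NN} reached
$s<(d-1)/2$ with vanishing noise, without a rate. Like these authors, we
test against a bounded solution of the backward $N$-particle equation. We
pair it with a different reference law and do not expand it in
correlations.

The other ingredients also have precedents. Comparing systems of $N$ and
$N-1$ particles is the idea of the cavity method \cite{MPV}. For singular
diffusions, finitely many particles are decoupled by partial Girsanov
transforms in the work of Jabir, Talay and Toma\v sevi\'c \cite{JTT},
Toma\v sevi\'c \cite{Tomasevic}, and Cazacu, Richard and Toma\v sevi\'c
\cite{CRT}. The conditional law of one particle given several others is
central to Lacker's entropy hierarchy \cite{Lacker}. Fournier, Hauray and
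Mischler \cite{FHM} used the Fisher information produced by entropy
dissipation to control a singular interaction. Bounds on total variation
by the $L^2$ norm of a difference of drifts are classical; see \cite{BRS}.
Splitting the force into near and far parts is also standard
\cite{HLP,JW}. The gradient estimate in Lemma~\ref{lem:limit} uses the
coupling of Guillin and Wang \cite{GW}. What is new, to our knowledge, is
the closed linear inequality for the distance \eqref{eq:delta-intro}
below.

\paragraph{Proof strategy.}
Let $G$ be the law of the system obtained by deleting particle $N$ from
\eqref{eq:particles}. We estimate
\begin{equation}\label{eq:delta-intro}
 \delta(t)=\|F_N(t)-G(t)\otimes f_t\|_1.
\end{equation}
The two dynamics differ in the force that particle $N$ exerts on the
others and in the force that it receives. We measure both under
$G\otimes f$. Under this law particle $N$ is independent of the others and
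has a bounded spatial density, so no bound on the marginals of $F_N$ is
needed.

\begin{enumerate}[label=\textup{(\roman*)}]
\item \emph{The force exerted by particle $N$.}
Split $K$ at the distance $N^{-1/d}$. The far part is small in $L^2$ and
is absorbed by the velocity diffusion. The near part is small only in
$L^1$. For this part we integrate by parts and use the bound
$\int_0^T\|\nabla_{v_i}G\|_1\dd t\le C$, which follows from entropy
dissipation. Together the two parts contribute $C\varepsilon_N$.

\item \emph{The force received by particle $N$.}
Here we integrate by parts onto $f$. If $\mathcal R(t)$ is the expected
$L^1(w\dd x)$ distance between the empirical field of the other particles
and $E(t)$, the result is
\[
 \delta(t)\le C\varepsilon_N+C\int_0^tu^{-1/2}\mathcal R(u)\dd u.
\]

\item \emph{Closing the estimate.}
The symmetry of $F_N$ shows that the marginals of $G$ satisfy
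$\|G_j-G_{j-1}\otimes f\|_1\le2\delta$ for \emph{every} $j$. Thus each
particle, conditioned on the preceding ones, has a law close to $f$. A
martingale decomposition of the empirical field then gives
$\mathcal R\le C(\delta+\varepsilon_N)$, with no loss in the power of
$\delta$.
\end{enumerate}
Gronwall's lemma yields $\delta\le C\varepsilon_N$, and summing the bounds
in (iii) over $j$ yields \eqref{eq:main}.

Section~\ref{sec:limit} bounds $f$ and $\nabla_vf$.
Section~\ref{sec:aux} introduces $G$ and bounds its velocity derivatives.
Section~\ref{sec:chaos} carries out steps (i)--(iii) and proves both
theorems. These calculations are made with a smooth force, uniformly in
the smoothing. Section~\ref{sec:dynamics}, which does not rely on their
results, removes the smoothing at fixed $N$. From now on
Assumption~\ref{ass:limit} is in force, and $C$ denotes constants
depending only on the quantities listed in Theorem~\ref{thm:main}.

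\section{Pointwise bounds for the limiting solution}\label{sec:limit}

For a force $A\in C([0,T];W^{1,\infty}(\D^m;\R^{dm}))$, consider
\begin{equation}\label{eq:sde}
 \dd X=V\dd t,\qquad \dd V=A(t,X)\dd t+\sqrt{2\sigma}\dd B.
\end{equation}
In the variables $(X,V-\sqrt{2\sigma}B)$ this is an ordinary differential
equation with a Lipschitz, divergence-free vector field. Hence, for each
Brownian path, the solution map $\Gamma_{\tau,t}$ from time $\tau$ to time
$t$ is a homeomorphism of $\Omega^m$ that preserves Lebesgue measure and
depends continuously on $(\tau,t)$. A density $g$ at time $\tau$ therefore
evolves into the density
\begin{equation}\label{eq:flow}
 \E\bigl[g\circ\Gamma_{\tau,t}^{-1}\bigr]
\end{equation}
at time $t$.

\begin{lemma}\label{lem:limit}
The solution of \eqref{eq:sde} with $m=1$, $A=E$ and initial law $f_0$ has
law $f_t$ at time $t$. Moreover, for $0<t\le T$,
\begin{equation}\label{eq:limit-bounds}
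 \rho_t(x)\le Cw(x),\qquad
 \int_{\R^d}|\nabla_vf_t(x,v)|\dd v\le Ct^{-1/2}w(x).
\end{equation}
\end{lemma}

\begin{proof}
Fix $t>0$ and $z=(x,v)$. The backward trajectory
$(\xi_u,\eta_u)=\Gamma_{t-u,t}^{-1}(z)$, $0\le u\le t$, solves
\begin{equation}\label{eq:backward}
 \dd\xi=-\eta\dd u,\qquad
 \dd\eta=-E(t-u,\xi)\dd u+\sqrt{2\sigma}\dd W,\qquad
 (\xi_0,\eta_0)=(x,v),
\end{equation}
where $W_u=B_{t-u}-B_t$ is a Brownian motion.

\emph{Representation.}
By It\^o's formula and \eqref{eq:vrfp}, $f(t-u,\xi_u,\eta_u)$ is a
nonnegative local martingale for $u<t$, and hence a supermartingale. Thus
$f_t\ge\E[f_\tau\circ\Gamma_{\tau,t}^{-1}]$ for $0<\tau<t$. Both sides
have integral one, so they agree almost everywhere. For bounded continuous
$\psi$ we get $\int\psi f_t=\E\int(\psi\circ\Gamma_{\tau,t})f_\tau$. We
may let $\tau\to0$, because $f_\tau\to f_0$ in $L^1$. This proves the
first assertion, and shows that $f_t$ agrees almost everywhere with
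\[
 \bar f_t(x,v):=\E f_0(\xi_t,\eta_t).
\]
Here we use a Borel version of $f_0$ satisfying \eqref{eq:data}
everywhere.

\emph{Decay.}
Put $S=1+T\|E\|_\infty+\sqrt{2\sigma}\sup_{u\le t}|W_u|$. Each moment of
$S$ is bounded uniformly in $t\le T$. From \eqref{eq:backward} we have
$|\eta_u-v|\le S$, and hence $|\xi_t-x|\le T(|\eta_t|+2S)$. Therefore
$\langle v\rangle\le CS\langle\eta_t\rangle$ and
$\langle x\rangle\le CS\langle\eta_t\rangle\langle\xi_t\rangle$. Since
$e^{-a_0|\eta|^2}\le C\langle\eta\rangle^{-M-d-1}$, the bound
\eqref{eq:data} gives
$f_0(\xi_t,\eta_t)\le CS^{M+d+1}w(x)\langle v\rangle^{-d-1}$. Consequently
\begin{equation}\label{eq:second-moment}
 \bigl(\E f_0(\xi_t,\eta_t)^2\bigr)^{1/2}
 \le Cw(x)\langle v\rangle^{-d-1}.
\end{equation}
Integration in $v$ proves the bound on $\rho_t$.

\emph{Gradient.}
For $h\in\R^d$, let $p(u)=u(1-u/t)^2h$. Then $p(0)=p(t)=p'(t)=0$ and
$p'(0)=h$, while $|p|\le t|h|$ and $|p''|\le4|h|/t$. The process
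$(\xi-p,\eta+p')$ starts at $(x,v+h)$ and ends at $(\xi_t,\eta_t)$. It
solves the differential equations in \eqref{eq:backward} with $\dd W$
replaced by $\dd W+\zeta\dd u$, where
\[
 \sqrt{2\sigma}\,\zeta_u=p''(u)+E(t-u,\xi_u-p(u))-E(t-u,\xi_u),
 \qquad |\zeta_u|\le C|h|/t.
\]
Girsanov's theorem gives
$\bar f_t(x,v+h)=\E[\Lambda f_0(\xi_t,\eta_t)]$ with
$\Lambda=\exp(-\int_0^t\zeta\cdot\dd W-\frac12\int_0^t|\zeta|^2\dd u)$.
We have $\E\Lambda=1$ and $\E\Lambda^2\le e^{C|h|^2/t}$. By the
Cauchy--Schwarz inequality and \eqref{eq:second-moment},
\[
 |\bar f_t(x,v+h)-\bar f_t(x,v)|
 \le C\bigl(e^{C|h|^2/t}-1\bigr)^{1/2}w(x)\langle v\rangle^{-d-1}.
\]
As $f_t$ is continuous, it satisfies the same inequality everywhere.
Dividing by $|h|$ and letting $h\to0$, we find
$|\nabla_vf_t|\le Ct^{-1/2}w(x)\langle v\rangle^{-d-1}$. Integration in
$v$ finishes the proof.
\end{proof}

\section{The auxiliary system and its velocity derivatives}\label{sec:aux}

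\subsection{Decomposition of the force}

Fix $N\ge2$, and set
\[
 n=N-1,\qquad r=N^{-1/d},\qquad
 \Kn=K\ind_{\{|x|\le r\}},\qquad \Kf=K\ind_{\{|x|>r\}}.
\]
The weight $w$ is integrable and bounded by one. We use \eqref{eq:kernel}
and polar coordinates on $\{|x|\le1\}$, and the boundedness of $K$
elsewhere, to obtain
\begin{equation}\label{eq:split}
 \begin{gathered}
 \bigl\||K|*w\bigr\|_\infty\le C,\qquad
 \|\Kn\|_1\le Cr^{d-s-1}\le C\varepsilon_N,\\
 \frac1N\bigl\||\Kf|^2*w\bigr\|_\infty
 \le\frac CN\Bigl(1+\int_r^1\ell^{\,d-2s-3}\dd\ell\Bigr)
 \le C\varepsilon_N^2.
 \end{gathered}
\end{equation}

For $L>\sup_{|x|>r}\phi(x)$, choose a smooth function $\theta_L$ with
$0\le\theta_L'\le1$, equal to the identity on $(-\infty,L]$ and constant
on $[L+1,\infty)$. Let $\phi_L=\theta_L\circ\phi$ and
$K_L=-\nabla\phi_L=\theta_L'(\phi)K$. The potential $\phi_L$ is even and
constant near the origin, and all its derivatives are bounded. Moreover,
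\begin{equation}\label{eq:KL}
 0\le\phi_L\le\phi,\qquad K_L=\Kf+\Kn_L,\qquad |\Kn_L|\le|\Kn|.
\end{equation}
For $m\in\{n,N\}$, consider the system
\begin{equation}\label{eq:regular}
 \dd X_i=V_i\dd t,\qquad
 \dd V_i=\frac1N\sum_{j\le m,\ j\ne i}K_L(X_i-X_j)\dd t
 +\sqrt{2\sigma}\dd B_i,\qquad 1\le i\le m,
\end{equation}
with initial law $f_0^{\otimes m}$. Denote its law by $F(t)$ for $m=N$,
and by $G(t)$ for $m=n$. Both laws are symmetric, and both have densities
by \eqref{eq:flow}. We write $F_j,G_j$ for their marginals in the first
$j$ particles, with $G_0=1$. The constants $C$ never depend on $N$ or $L$.

\subsection{Entropy dissipation}

\begin{lemma}\label{lem:fisher}
The density $G$ is smooth for $t>0$, and
\[
 \int_0^T\|\nabla_{v_i}G(t)\|_1\dd t\le C,\qquad 1\le i\le n.
\]
\end{lemma}

\begin{proof}
Write the generator of \eqref{eq:regular}, with $m=n$, as
$\mathcal T+\sigma\Delta_V$. The vector field $\mathcal T$ is smooth and
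divergence free, and $\partial_tG+\mathcal TG=\sigma\Delta_VG$ in
distributions. The fields $\partial_t+\mathcal T$, $\nabla_{v_i}$ and
$[\nabla_{v_i},\partial_t+\mathcal T]=\nabla_{x_i}$ span all directions.
Thus H\"ormander's hypoellipticity theorem \cite{Hormander} shows that $G$
is smooth for $t>0$. By \eqref{eq:flow}, $G\le C_0^n$.

We first bound the entropy at time $T$ from below.
Proposition~\ref{prop:dynamics} and symmetry give $\E|V_i(t)|^2\le C$.
Since $\log\langle\cdot\rangle$ is Lipschitz and has a finite integral
against $f_0$, we also have $\E\log\langle X_i(T)\rangle\le C$. Let $\nu$
be the probability density on $\Omega$ proportional to
$\langle x\rangle^{-d-1}e^{-|v|^2}$. Relative entropy is nonnegative, so
\begin{equation}\label{eq:entropy}
 \int G(T)\log G(T)\ge\int G(T)\log\nu^{\otimes n}\ge-Cn.
\end{equation}

For $0<\kappa\le1$, put $\beta(g)=\int_0^g\log(u+\kappa)\dd u$. Then
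\[
 (\partial_t+\mathcal T-\sigma\Delta_V)\beta(G)
 =-\sigma\frac{|\nabla_VG|^2}{G+\kappa},\qquad
 G\log G-G\le\beta(G)\le G\log(C_0^n+1),
\]
and $|\beta(G)|\le C_{\kappa,n}G$. Let $0\le\chi\le1$ be a smooth,
compactly supported function of the noncompact variables, equal to one
near zero, and let $\chi_R=\chi(\cdot/R)$. At fixed $N,L$, the functions
$(\mathcal T+\sigma\Delta_V)\chi_R$ are uniformly bounded for $R\ge1$ and
tend to zero pointwise. Integrate the identity against $\chi_R$ over
$[\tau,T]\times\Omega^n$, where $\tau>0$, and let $R\to\infty$. Dominated
convergence, Fatou's lemma and \eqref{eq:entropy} give
\[
 \sigma\int_\tau^T\!\!\int\frac{|\nabla_VG|^2}{G+\kappa}
 \le\int\beta(G(\tau))-\int\beta(G(T))\le Cn.
\]
Now let $\kappa,\tau\to0$. By symmetry,
$\int_0^T\!\int|\nabla_{v_i}G|^2/G\le C$ for each $i$, the integrand being
zero where $G=0$. Since $G(t)$ has mass one,
$\|\nabla_{v_i}G(t)\|_1^2\le\int|\nabla_{v_i}G(t)|^2/G(t)$. The
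Cauchy--Schwarz inequality in time concludes the proof.
\end{proof}

\section{Propagation of chaos on a fixed time interval}\label{sec:chaos}

Keep $N$ and $L$ fixed, and put $Q(t)=G(t)\otimes f_t$. The field created
by the first $n$ particles is
\[
 E_N(x)=\frac1N\sum_{j=1}^nK_L(x-x_j).
\]
The two quantities to be estimated are
\[
 \delta(t)=\|F(t)-Q(t)\|_1,\qquad
 \mathcal R(t)=\int_{\Omega^n}\Bigl(\int_\D|E_N(x)-E(t,x)|\,w(x)\dd x\Bigr)
 G(t)\dd z_1\cdots\dd z_n.
\]

\subsection{Comparison with the auxiliary system}

\begin{lemma}\label{lem:duality}
For $0\le t\le T$,
\[
 \delta(t)\le C\varepsilon_N+C\int_0^tu^{-1/2}\mathcal R(u)\dd u.
\]
\end{lemma}

\begin{proof}
Let $\mathcal L$ be the generator of \eqref{eq:regular} with $m=N$. By
Lemma~\ref{lem:limit}, $Q$ is the law of the diffusion with initial law
$f_0^{\otimes N}$ and generator $\mathcal L-U\cdot\nabla_V$, where
\[
 U_i=\frac1NK_L(x_i-x_N)\quad(i\le n),\qquad U_N=E_N(x_N)-E(u,x_N)
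\]
at time $u$. Write $U=U'+U''$, with
\[
 \begin{aligned}
 U_i'&=\tfrac1N\Kn_L(x_i-x_N)\quad(i\le n),&\qquad U_N'&=U_N,\\
 U_i''&=\tfrac1N\Kf(x_i-x_N)\quad(i\le n),&U_N''&=0.
 \end{aligned}
\]
Both fields are bounded and independent of the velocities. Set
\[
 a=\int_0^t\|U'\cdot\nabla_VQ\|_1\dd u,\qquad
 b^2=\int_0^t\!\!\int|U''|^2Q\dd u.
\]
In $b^2$, and in the terms $i\le n$ of $a$, we integrate first in $z_N$.
Using \eqref{eq:limit-bounds}, \eqref{eq:split}, \eqref{eq:KL} and
Lemma~\ref{lem:fisher}, we obtain
\begin{align}
 b^2&\le\frac{n}{N^2}\int_0^t\bigl\||\Kf|^2*\rho_u\bigr\|_\infty\dd u
 \le C\varepsilon_N^2,\label{eq:b}\\
 a&\le\frac1N\sum_{i\le n}\int_0^t
 \bigl\||\Kn|*\rho_u\bigr\|_\infty\|\nabla_{v_i}G(u)\|_1\dd u
 +\int_0^t\!\!\int|U_N|\,G(u)\,|\nabla_vf_u(z_N)|\dd u\notag\\
 &\le C\varepsilon_N+C\int_0^tu^{-1/2}\mathcal R(u)\dd u.\label{eq:a}
\end{align}
It remains to show that $\delta(t)\le C(a+b)$.

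Take $\psi\in C_c^\infty(\Omega^N)$ with $|\psi|\le1$, and let
$\Phi(u,\cdot)=\E[\psi\circ\Gamma_{u,t}]$, where $\Gamma$ is the flow of
\eqref{eq:regular} with $m=N$. The drift of that system has bounded
derivatives of every positive order. Hence $\Phi$ is $C^1$ in time and
smooth in the phase variables, with phase derivatives bounded at fixed
$N,L$. It satisfies
\[
 |\Phi|\le1,\qquad \Phi(t)=\psi,\qquad
 (\partial_u+\mathcal L)\Phi=0,\qquad
 (\partial_u+\mathcal L)\Phi^2=2\sigma|\nabla_V\Phi|^2,
\]
and $\int\Phi(0)Q(0)=\int\psi F(t)$. Put
$I^2=\int_0^t\!\int|\nabla_V\Phi|^2Q\dd u<\infty$. Apply It\^o's formula
to $\Phi$ and to $\Phi^2$ along the diffusion with law $Q$, and take
expectations. This gives
\begin{equation}\label{eq:two-identities}
 \int\psi\,(F(t)-Q(t))=\int_0^t\!\!\int U\cdot\nabla_V\Phi\;Q\dd u,\qquad
 2\sigma I^2\le1+\int_0^t\!\!\int U\cdot\nabla_V(\Phi^2)\;Q\dd u.
\end{equation}
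In the terms containing $U'$ we integrate by parts in the velocities. This
is legitimate because $\nabla_VQ\in L^1((0,T)\times\Omega^N)$ by
Lemmas~\ref{lem:limit} and~\ref{lem:fisher}. Since $|\Phi|\le1$, each of
these terms is at most $a$ in absolute value. To the terms containing
$U''$ we apply the Cauchy--Schwarz inequality. Thus
\eqref{eq:two-identities} yields
\[
 \Bigl|\int\psi\,(F(t)-Q(t))\Bigr|\le a+bI,\qquad
 2\sigma I^2\le1+a+2bI.
\]
The second inequality implies $\sigma I^2\le1+a+b^2/\sigma$. As $b\le C$
by \eqref{eq:b}, we get $I\le C(1+a)$, and so $a+bI\le C(a+b)$. Taking the
supremum over $\psi$ gives $\delta(t)\le C(a+b)$. The lemma now follows
from \eqref{eq:b} and \eqref{eq:a}.
\end{proof}

\subsection{Marginals and the empirical field}

In this subsection the time $t\in(0,T]$ is fixed and omitted from the
notation. For $1\le j\le n$, let $H_j=G_j-G_{j-1}\otimes f$.

\begin{lemma}\label{lem:marginals}
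For $1\le j\le n$ and $1\le k\le N$,
\[
 \|H_j\|_1\le2\delta,\qquad \|F_k-f^{\otimes k}\|_1\le(2k-1)\delta.
\]
\end{lemma}

\begin{proof}
Take the marginal of $F-G\otimes f$ first in $(z_1,\dots,z_j)$, and then
in $(z_1,\dots,z_{k-1},z_N)$. Since $F$ is symmetric, we obtain
\[
 \|F_j-G_j\|_1\le\delta,\qquad \|F_k-G_{k-1}\otimes f\|_1\le\delta.
\]
The choice $k=j$ proves the first claim. The second follows from the
identity
\[
 F_k-f^{\otimes k}=(F_k-G_{k-1}\otimes f)
 +\sum_{j=1}^{k-1}H_j\otimes f^{\otimes(k-j)}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:field}
We have $\mathcal R\le C(\delta+\varepsilon_N)$.
\end{lemma}

\begin{proof}
Regard $(z_1,\dots,z_n)$ as a random variable with law $G$. For a random
field $Y$ on $\D$, write $\|Y\|_*=\E\int_\D|Y(x)|w(x)\dd x$, so that
$\mathcal R=\|E_N-E\|_*$. Set
\[
 g_j(x)=\Kf(x-x_j),\qquad
 \bar g_j(x)=\E[g_j(x)\mid z_1,\dots,z_{j-1}],\qquad
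 \bar g=\Kf*\rho.
\]
By \eqref{eq:KL},
\[
 E_N-E=\Bigl(\frac1N\sum_{j\le n}\Kn_L(\cdot-x_j)-\Kn*\rho-\frac{\bar g}N\Bigr)
 +\frac1N\sum_{j\le n}(g_j-\bar g_j)
 +\frac1N\sum_{j\le n}(\bar g_j-\bar g).
\]
We bound the three terms using \eqref{eq:split}. Since $w\le1$, the first
has norm at most
\[
 2\|\Kn\|_1+\frac1N\bigl\||K|*w\bigr\|_\infty\le C\varepsilon_N.
\]
For each $x$, the second is a sum of bounded martingale differences. By
the Cauchy--Schwarz inequality and orthogonality,
\[
 \Bigl\|\frac1N\sum_{j\le n}(g_j-\bar g_j)\Bigr\|_*^2
 \le\frac{\|w\|_1}{N^2}\sum_{j\le n}\E\int_\D|g_j|^2w\dd x
 \le\frac CN\bigl\||\Kf|^2*w\bigr\|_\infty\le C\varepsilon_N^2.
\]
For the third, the definition of conditional expectation gives
\[
 \bigl(\bar g_j(x)-\bar g(x)\bigr)G_{j-1}
 =\int_\Omega\Kf(x-x_j)\,H_j\dd z_j.
\]
Take absolute values, integrate against $w(x)\dd x$, and then integrate in
the remaining variables. By Lemma~\ref{lem:marginals},
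\[
 \|\bar g_j-\bar g\|_*\le\bigl\||K|*w\bigr\|_\infty\|H_j\|_1\le C\delta.
\]
Adding the three bounds proves the lemma.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The case $N=1$ is trivial, since $\varepsilon_1=1$ and the left side of
\eqref{eq:main} is at most $2$. For $N\ge2$, Lemmas~\ref{lem:duality}
and~\ref{lem:field} give
\[
 \delta(t)\le C\varepsilon_N+C\int_0^tu^{-1/2}\delta(u)\dd u,
 \qquad 0\le t\le T.
\]
The function $\delta$ is bounded by $2$ and is lower semicontinuous, since
$F$ and $Q$ are weakly continuous in time. Gronwall's lemma therefore
gives $\delta(t)\le Ce^{2C\sqrt T}\varepsilon_N$. By
Lemma~\ref{lem:marginals} and Proposition~\ref{prop:dynamics},
\[
 \|F_{N,k}(t)-f_t^{\otimes k}\|_{\TV}
 \le\|F_N(t)-F(t)\|_{\TV}+(2k-1)\delta(t)
 \le\frac{CN^2}L+Ck\varepsilon_N.
\]
The constants do not depend on $L$. Letting $L\to\infty$ proves
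\eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:coulomb}]
We use the same existence theorem as \cite{JW}. It is due to Victory and
O'Dwyer \cite{VO} and Bouchut \cite{Bouchut}, and is formulated in
\cite[Theorem~1.1 and Remark~1.1]{HLP}. Suppose that
$0\le f_0\in W^{1,1}\cap W^{1,\infty}(\R^6)$ and that
$\langle v\rangle^{m_0}f_0\in W^{1,\infty}(\R^6)$ for some $m_0>6$. Then,
for every $T$, the VPFP equation has a unique classical solution on
$[0,T]$. This solution is nonnegative, conserves mass, and satisfies
$E\in C([0,T];W^{1,\infty}(\R^3))$.

Our datum meets these conditions with $m_0=8$, because
$\langle x\rangle^{-M}\langle v\rangle^8e^{-a_0|v|^2}$ is bounded and
integrable. It also satisfies \eqref{eq:data}. Thus
Assumption~\ref{ass:limit} holds for every finite $T$, and
Theorem~\ref{thm:main} applies with $\varepsilon_N=N^{-1/3}$.
\end{proof}

\section{Particle dynamics and force regularization}\label{sec:dynamics}

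We close with the energy estimate used above. It requires only the bound
\eqref{eq:data} on the initial density. For $N=1$ there is no interaction,
so we assume $N\ge2$.

\begin{proposition}\label{prop:dynamics}
For $m\in\{N-1,N\}$, the solution of \eqref{eq:regular} satisfies
\[
 \sup_{t\le T}\sum_{i\le m}\E|V_i(t)|^2\le Cm.
\]
System \eqref{eq:particles} has a pathwise unique strong solution on
$[0,T]$, almost surely without collisions, and
\[
 \sup_{t\le T}\|F_N(t)-F(t)\|_{\TV}\le CN^2/L.
\]
\end{proposition}

\begin{proof}
Along \eqref{eq:regular}, consider the nonnegative energy
\[
 \mathcal H=\frac12\sum_{i\le m}|V_i|^2
 +\frac1N\sum_{i<j\le m}\phi_L(X_i-X_j).
\]
By \eqref{eq:kernel} and \eqref{eq:data}, $\|\phi*\rho_0\|_\infty\le C$.
Since $\phi_L\le\phi$, it follows that $\E\mathcal H(0)\le Cm$. The
interaction terms cancel in It\^o's formula, which leaves
\[
 \mathcal H(t)=\mathcal H(0)+d\sigma mt
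 +\sqrt{2\sigma}\sum_{i\le m}\int_0^tV_i\cdot\dd B_i.
\]
The last term is a martingale, because $K_L$ is bounded and the initial
velocities are square integrable. So $\mathcal H$ is a submartingale with
$\E\mathcal H(t)\le Cm$, which proves the first estimate.

Now take $m=N$. By Doob's inequality, the event
$\mathcal A_L=\{\sup_{t\le T}\mathcal H(t)<L/N\}$ has probability at least
$1-CN^2/L$. On this event $\phi_L(X_i-X_j)<L$ for all $i\ne j$ and
$t\le T$. Since $\phi_L\ge L$ wherever $\phi\ge L$, we also have
$\phi(X_i-X_j)<L$. Thus, on $\mathcal A_L$, the regularized trajectory has
no collision and solves \eqref{eq:particles} on $[0,T]$.

The initial positions are almost surely distinct. Away from collisions the
drift in \eqref{eq:particles} is locally Lipschitz, so this system has a
pathwise unique maximal collision-free strong solution. Construct it from
the same initial states and Brownian motions as \eqref{eq:regular}. On
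$\mathcal A_L$ it exists on $[0,T]$ and equals the regularized trajectory.
Since $\Pp(\mathcal A_L)\to1$ as $L\to\infty$, it exists on $[0,T]$ almost
surely. Finally,
$\|F_N(t)-F(t)\|_{\TV}\le2\Pp(\mathcal A_L^c)\le CN^2/L$.
\end{proof}

\end{document}
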